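\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Rounds versus qubits in distributed colorings of bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an additive constant, the number of rounds needed to color a bounded degree graph on $n$ vertices by a distributed algorithm with unlimited classical messages and $B\ge1$ qubits per edge per round. It is the positive part of $\frac12(\log^*n-\log^*(B+\log^*n))$. In particular, Linial's $\Omega(\log^*n)$ bound for cycles holds for quantum algorithms of bounded quantum bandwidth, and constant time is possible if and only if $B$ is at least some fixed iterated logarithm of $n$.
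\end{abstract}

\bigskip

Let the vertices of an $n$-vertex graph be quantum computers. They know $n$, they have distinct identifiers from $\{1,\ldots,n^\gamma\}$ for a fixed integer $\gamma\ge1$, and initially they share no entanglement. A {\it $(T,B)$-algorithm} runs for $T$ synchronous rounds. In each round, every vertex sends to each neighbor a classical message of arbitrary length, together with $B$ qubits. Local memory, computation and measurements are unrestricted, and at the end every vertex outputs a color. The case $B=0$ is the randomized LOCAL model, and with no bound on $B$ we get the quantum-LOCAL model. Write $\tow_0(x)=x$ and $\tow_{k+1}(x)=2^{\tow_k(x)}$, let $\log^*x$ be the least $k$ with $\tow_k(1)\ge x$, and put
\[
\tau(n,B)=\tfrac12\max\bigl\{0,\ \log^*n-\log^*(B+\log^*n)\bigr\}.
\]

\begin{theorem}\label{main}
Fix $\Delta\ge2$ and $q\ge\Delta+1$. The least $T$ for which some $(T,B)$-algorithm properly $q$-colors every $n$-vertex graph of degrees at most $\Delta$, with probability at least $1/2$ for every choice of identifiers, is
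\[
\tau(n,B)+O(1),
\]
uniformly in $n\ge 3$ and $B\ge1$. The lower bound holds already for oriented cycles, and the upper bound is attained with success probability $1$.
\end{theorem}

So a constant number of qubits per round saves $\frac12\log^*\log^*n+O(1)$ of the $\frac12\log^*n+O(1)$ rounds that classical algorithms need. At the other end, $\log\log\cdots\log n$ qubits, with any fixed number of logarithms, are enough for constant time.

The lower bound comes from a statement about stationary processes. Call an algorithm {\it anonymous} if all vertices follow the same rules and have no identifiers. Such an algorithm can be run on the oriented line $\Z$.

\begin{theorem}\label{line}
For every $q$ there is a $C$ such that, for all $T,B\ge1$, the output $(X_v)_{v\in\Z}$ of any anonymous $(T,B)$-algorithm with $q$ colors satisfies
\[
\Prob(X_0=X_1)\ \ge\ 1/\tow_{2T+C}(B+T).
\]
\end{theorem}

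For the upper bound we need two standard facts about the free product $\Gamma$ of $s\ge3$ copies of $\Z/2\Z$, whose Cayley graph is the $s$-regular tree.

\begin{theorem}[\cite{K}, \cite{BHV}, \cite{Ha}]\label{free}
(a) If $\Gamma$ acts on a countable set $S$ with amenable stabilizers, then the average of the $s$ generators has norm at most $2/\sqrt s$ on $\ell^2(S)$.

(b) If $f:\Gamma\to\C$ is supported on the words of length exactly $j$, then convolution by $f$ has norm at most $(j+1)\|f\|_2$ on $\ell^2(\Gamma)$.
\end{theorem}

Part (a) is Kesten's formula for the spectral radius of the tree, combined with the weak containment of $\ell^2(S)$ in the regular representation. Part (b) is Haagerup's inequality, whose proof for free groups applies to $\Gamma$ unchanged: splitting the convolution according to the number of cancelled letters gives $j+1$ operators, each a direct sum of matrices of Hilbert--Schmidt norm at most $\|f\|_2$.

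The classical complexity of coloring cycles was found by Cole and Vishkin \cite{CV}, Linial \cite{L} and Naor \cite{N}. Gavoille, Kosowski and Markiewicz \cite{GKM} asked what happens for quantum algorithms. A growing lower bound cannot follow from the independence of distant outputs, since finitely dependent colorings exist on $\Z$ (Holroyd and Liggett \cite{HL}) and on all bounded degree graphs (Tim\'ar \cite{T}, Akbari et al.\ \cite{A}). Such arguments do work for rooted trees of unbounded degree \cite{FMZ}. For cycles, Coiteux-Roy et al.\ \cite{C} ruled out fast anonymous algorithms that use finitely many qubits and never err, and Gur and Li \cite{GL} ruled out $4$-coloring in one round of one-way communication.

Flin, Li and Suomela \cite{FLS} recently showed that $O(1)$ rounds suffice with high probability, using $O(\log n)$ qubits, and that this number of qubits is optimal in their setting. This leaves the question of how much of the communication has to be quantum. As far as we know, with free classical messages no superconstant lower bound on the number of rounds was known for any $B\ge1$, and no constant time algorithm with $B=o(\log n)$ had appeared. Theorem \ref{main} answers the question for every $B$.

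To prove Theorem \ref{line} we turn the quantum algorithm into a classical one, in which each vertex sends its classical messages to its true neighbors but feeds its quantum messages back to itself. This is related to two ideas of \cite{C}, where vertices guess that their neighbors' teleportation keys equal their own, and where the trace of a transfer matrix gives the contradiction. The bounds obtained there depend on the full local dimension, which includes the classical data. We will also use that block factors have long constant runs. The next lemma is a weak form of a result of Alon and Feldheim \cite{AF}, and we include the standard argument.

\begin{lemma}\label{runs}
If $U_1,U_2,\ldots$ are iid and $f$ is a measurable function of $r$ variables with at most $z$ values, then $f(U_i,\ldots,U_{i+r-1})$, $i=1,\ldots,m$, are all equal with probability at least $1/\tow_r(zm)$.
\end{lemma}

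\begin{proof}
Let $M=\tow_{r-1}(zm)+1$, and color each increasing $r$-tuple from $\{1,\ldots,M\}$ by the value of $f$ on the corresponding $U_i$. Call an increasing $(m+r-1)$-tuple a {\it run} if its $m$ consecutive $r$-tuples have the same color. Suppose there is no run. Label each $r$-tuple by its color and the length of the longest monochromatic chain of consecutive $r$-tuples ending in it. This uses at most $zm$ labels, and $(i_1,\ldots,i_r)$ and $(i_2,\ldots,i_{r+1})$ always get different labels. Labelling each $(r-1)$-tuple by the set of labels of its extensions to the right preserves this property. After $r-1$ such steps, the $M$ singletons have distinct labels from a set of size $M-1$, a contradiction. So a run always exists. There are at most $2^{M-1}$ candidates, and they are equally likely to be runs.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{line}]
Let $b=2^B$. A vertex performs steps $t=0,\ldots,T$, separated by the $T$ rounds. Its {\it history} consists of its earlier measurement outcomes and the classical messages it has received. We may assume that it always sends its whole history. Since nothing has to be discarded from the memory, we may also assume that step $t$ is given by operators
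\[
K_k:\ E_{t-1}\otimes \mathrm{In}\to E_t\otimes\mathrm{Out},\qquad \sum_kK_k^*K_k=1,
\]
which depend on the history, with $k$ ranging over a countable set of outcomes. Here $E_{-1}=\C$, and $\mathrm{In}$ and $\mathrm{Out}$ are copies of $\C^b\otimes\C^b$ holding the two incoming and the two outgoing quantum messages. There is no $\mathrm{In}$ for $t=0$ and no $\mathrm{Out}$ for $t=T$. The color is a function of the final history. Given the history and $k$, replace $E_t$ by its smallest subspace for which $E_t\otimes \mathrm{Out}$ contains the image of $K_k$, and fix an orthonormal basis of it. Then $\dim E_t\le b^4\dim E_{t-1}$. So all the $K_k$ are matrices with at most $D=b^{4T+6}$ rows and columns, and $\sum_k\|K_k\|^2\le D$. Set
\[
\Lambda=2D,\qquad m=2T+2,\qquad g=m(T+1),\qquad \eta=\Lambda^{-4g}.
\]

We define a classical randomized algorithm, the {\it simulation}. Before step $t$, each vertex stores a history and a unit vector $\varphi_{t-1}\in E_{t-1}\otimes\mathrm{In}$, starting from $\varphi_{-1}=1$. Let $p_k=\|K_k\varphi_{t-1}\|^2$. Call $k$ {\it tame} if $p_k>0$ and $\|K_k\|^2\le\Lambda p_k$. The $p_k$ sum to $1$, and those of the outcomes that are not tame sum to at most $1/2$. The vertex picks a tame $k$ with probability proportional to $p_k$, hence with probability at most $2p_k$. It puts
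\[
L_t=K_k/\sqrt{p_k},\qquad\text{so that }\|L_t\|\le\sqrt\Lambda .
\]
It obtains $\varphi_t$ from the unit vector $L_t\varphi_{t-1}$ by regarding the message it sends to the right as the one arriving from the left, and the message it sends to the left as the one arriving from the right. Histories are exchanged with the true neighbors. Write $L_{v,t}$ for the matrix $L_t$ of vertex $v$.

The {\it label} of $v$ consists of its color, the sizes of $L_{v,0},\ldots,L_{v,T}$, and the real and imaginary parts of their entries, rounded down to multiples of $\eta/2D$. There are $z\le q\Lambda^{O(g^2D^2)}$ labels, and the label of $v$ is a function of iid random variables attached to $v-T,\ldots,v+T$. By Lemma \ref{runs}, the vertices $1,\ldots,m$ have equal labels with probability at least $1/\tow_{2T+1}(zm)$.

Consider the set of steps $\mathcal C=\{(v,t):0\le t\le T,\ 1+t\le v\le m-t\}$. It has at most $g$ elements, and it contains the last steps of the vertices $T+1$ and $T+2$. With every step, it also contains the steps that supply its inputs. Let $\kappa$ be a list of outcomes of the steps in $\mathcal C$, and let $P(\kappa)$ and $\tilde P(\kappa)$ be its probability in the quantum algorithm and in the simulation. If $\tilde P(\kappa)>0$, then $\kappa$ determines the matrices $L_{v,t}$ and the corresponding numbers $p_{v,t}$ for $(v,t)\in\mathcal C$. Let $\Psi$ be the vector obtained by composing these matrices with the true wiring of the quantum messages. Its tensor factors are the memories and the messages that leave $\mathcal C$. Then
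\begin{equation}\label{compare}
P(\kappa)=\|\Psi\|^2\prod_{(v,t)\in\mathcal C}p_{v,t}\ \ge\ 2^{-g}\,\|\Psi\|^2\,\tilde P(\kappa).
\end{equation}
Call such a $\kappa$ {\it flat} if $T+1$ and $T+2$ get the same color and, for all $(v,t)\in\mathcal C$, the matrix $L_{v,t}$ has the size of $L_{T+1,t}$ and satisfies $\|L_{v,t}-L_{T+1,t}\|\le\eta$. If $1,\ldots,m$ have equal labels, then $\kappa$ is flat. We claim that $\|\Psi\|\ge\frac12\Lambda^{-2g}$ for every flat $\kappa$.

Write $L_t=L_{T+1,t}$, and let $\Psi_0$ be defined as $\Psi$, but with $L_t$ in place of each $L_{v,t}$. Replacing the matrices one at a time, we get
\[
\|\Psi-\Psi_0\|\le g\eta\Lambda^{g/2}\le\tfrac12\Lambda^{-2g}.
\]
Now compose $L_0,\ldots,L_T$ along the memory only, and pair the final memory with the vector $\varphi_T$ of vertex $T+1$. This gives a $b^{2T}\times b^{2T}$ matrix $A$. Its rows are indexed by the basis states of the $2T$ messages crossing the edge on the left, and its columns by those of the corresponding messages crossing the edge on the right. Wiring two neighbors together is matrix multiplication, and the wiring used in the simulation is the trace. Therefore
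\[
\Tr A=\langle\varphi_T,\varphi_T\rangle=1 .
\]
So $A$ has an eigenvalue of modulus at least $1/D$, and $A^m$ has an entry of modulus at least $D^{-m-1}$. This entry is an amplitude of the circuit in which each of $1,\ldots,m$ applies $L_0,\ldots,L_T$, basis vectors are fed in at the two ends, and the result is paired with a unit vector. The steps in $\mathcal C$ can be performed first, and they produce $\Psi_0$. Each of the other steps has norm at most $\sqrt\Lambda$. Hence $\|\Psi_0\|\ge D^{-m-1}\Lambda^{-g/2}\ge\Lambda^{-2g}$, and the claim follows.

Summing \eqref{compare} over the flat $\kappa$, we obtain
\[
\Prob(X_{T+1}=X_{T+2})\ \ge\ \Lambda^{-5g}/\tow_{2T+1}(zm).
\]
Both $\Lambda^{5g}$ and $zm$ are at most $\tow_{C'}(B+T)$, with $C'$ depending only on $q$. This proves the theorem.
\end{proof}

\begin{remark}
The simulation need not produce a proper coloring, nor anything close to the output distribution of the quantum algorithm. The two are compared only on the rare event that many consecutive vertices apply almost the same matrices.
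\end{remark}

We turn to the upper bound. The algorithm of \cite{FLS} has a small error probability on each edge, and its registers grow with $n$ in order to beat a union bound. We remove this error when the vertices already have a proper $N$-coloring, with registers whose size depends only on $N$. The support condition in the next lemma is from \cite{GL}, and the iteration in its proof is a variant of the one in \cite{FLS}. What we add is that for distinct labels the error can be made small in operator norm, and can then be absorbed using one more qubit. Below, $C$ denotes absolute constants, and a bar denotes entrywise complex conjugation.

\begin{lemma}\label{exact}
There is a constant $q_0$ with the following property. For every $N\ge2$ there are spaces $H_1,\ldots,H_N$ of dimension at most $\tow_C(N)$, with fixed orthonormal bases, and orthogonal projections $P^i_1,\ldots,P^i_{q_0}$ on $H_i$, such that for all $i<j$ there are positive semidefinite operators $M^{ij}_1,\ldots,M^{ij}_{q_0}$ on $H_i\otimes H_j$ with
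\[
\sum_cM^{ij}_c=1,\qquad \operatorname{range}M^{ij}_c\subset\operatorname{range}\bigl((1-\bar P^i_c)\otimes P^j_c\bigr).
\]
\end{lemma}

Most of the projections will come from random representations of $\Gamma$. Let $d\ge16$ be even. For each generator $a$, independently, take a uniform perfect matching of $\{1,\ldots,d\}$. For each of its edges $uv$ take an independent uniform $\omega$ on the unit circle, and set $\pi(a)e_u=\omega e_v$ and $\pi(a)e_v=\bar\omega e_u$. This defines a unitary representation $\pi$ of $\Gamma$. For a matrix valued function $F$ on $\Gamma$, write $\|F\|_1$ and $\|F\|_2$ for the $\ell^1$ and $\ell^2$ norms of $h\mapsto\|F(h)\|$. The proof of the following estimate uses the coincidence count of Broder and Shamir \cite{BS}.

\begin{lemma}\label{norm}
Let $F$ take values in $k\times k$ matrices and be supported on words of length at most $\ell$, where $\ell\ge1$. With probability at least $1-33\,k\,s^\ell(\ell\log_22d)^4d^{-1/2}$,
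\[
\Bigl\|\sum_hF(h)\otimes\pi(h)\Bigr\|\ \le\ 2\sqrt{\ell+1}\ \|F\|_2^{1/4}\,\|F\|_1^{3/4}.
\]
\end{lemma}

\begin{proof}
First we show that $|\E\Tr\pi(w)|\le2j^4/d$ for a reduced word $w$ of length $j\ge1$. This is trivial for $j>d/4$, so let $j\le d/4$. Starting from a point $u$, the word defines a non-backtracking walk in the union of the matchings. After averaging over the phases, the $u$'th diagonal entry of $\pi(w)$ vanishes unless the walk is closed and crosses each edge equally often in the two directions. Such a walk is nontrivial in the fundamental group of the graph it traces, but trivial in homology. So that graph has at least two independent cycles. Expose the edges along the walk. Then on at least two occasions a newly exposed edge must end at a point already visited, and each time this has conditional probability at most $j/(d-2j)\le 2j/d$. Thus $|\E\Tr\pi(w)|\le d\binom j2(2j/d)^2\le 2j^4/d$.

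Let $Y=\sum_hF(h)\otimes\pi(h)$, where we may assume $F\ne0$. Put $\alpha=(\ell+1)^2\|F\|_2$, $\beta=\|F\|_1$ and $\rho=\beta/\alpha$. Then $\rho\le s^\ell$, and we want to show $\|Y\|\le2\alpha^{1/4}\beta^{3/4}$. For $\rho\le2$ this follows from $\|Y\|\le\beta$. Otherwise let $p$ be the least integer with $\rho^p\ge d$, so that $p\le\log_22d$ and $\rho^p\le\rho d$. By Theorem \ref{free}(b), convolution by $h\mapsto\|F(h)\|$ has norm at most $\alpha$. Expanding $(Y^*Y)^p$ and separating the words equal to the identity from the others, we get
\[
\E\|Y\|^{2p}\le\E\Tr(Y^*Y)^p\le k\bigl(d\alpha^{2p}+32(p\ell)^4\beta^{2p}/d\bigr).
\]
By Markov's inequality, the probability that $\|Y\|>\alpha^{1/4}\beta^{3/4}$ is at most
\[
k\bigl(d\rho^{-3p/2}+32(p\ell)^4\rho^{p/2}/d\bigr)\le 33\,k\,(p\ell)^4s^\ell d^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{exact}]
Let $s=10^{100}$ and $q_0=2s+16$.

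We begin with $16$ projections on a qubit. For $c=(\alpha,\beta)\in\{0,1,-1,\sqrt{-1}\}^2$ and real $\theta$, let $Q_c(\theta)$ be the projection onto the vector $(1,(1-\theta)\alpha+\theta\beta)\in\C^2$, and let
\[
J_c(\theta,\theta')=(1-\bar Q_c(\theta))\otimes Q_c(\theta').
\]
The projections onto the four vectors $(1,\alpha)$ form a basis of the $2\times2$ matrices. So do their images under the invertible linear map $Y\mapsto(\Tr Y)1-Y^{\top}$. Hence the $J_c(0,1)$ form a basis of the $4\times4$ matrices. Multiply each $J_c(\theta,\theta')$ by the squared norms of its two defining vectors. The entries become polynomials in $\theta,\theta'$ of degree at most $4$ with Gaussian integer coefficients, and the $16\times16$ determinant $\delta(\theta,\theta')$ of these entries is a nonzero polynomial. The product $\prod_{i<j}\delta(\theta_i,\theta_j)$ has degree at most $32N^2$, so it is nonzero for some integers $\theta_1,\ldots,\theta_N\in[0,32N^2]$. Fix these. Then $|\delta(\theta_i,\theta_j)|\ge1$ for $i<j$. By Cramer's rule, every self-adjoint $4\times4$ matrix $Z$ with $\|Z\|\le1$ can be written as
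\begin{equation}\label{span}
Z=\sum_c\lambda_cJ_c(\theta_i,\theta_j),\qquad \lambda_c\text{ real},\quad|\lambda_c|\le N^{C}.
\end{equation}
Choose a positive integer $m=O(\log N)$ with $10^{-m}N^C\le1/16$.

Next we find an approximate solution in the group algebra of $\Gamma\times\Gamma$. For a generator $a$, write $x=(a,e)$ and $y=(e,a)$, and define the projections $k_{a,\pm}=(1\mp x)(1\pm y)/4$. Let
\[
\Phi(f)=\frac8s\sum_{a,\pm}k_{a,\pm}\,f\,k_{a,\pm}
=f+\frac1s\sum_a\bigl(xfx+yfy+xyfxy-xyf-fxy-xfy-yfx\bigr).
\]
Each of the seven terms in the last sum comes from an action of $\Gamma$ on $\Gamma\times\Gamma$. The last four actions are free. The first three fix $\{e\}\times\Gamma$, $\Gamma\times\{e\}$ and $\{(e,e)\}$ pointwise, respectively. All their other stabilizers are cyclic, since nontrivial elements of $\Gamma$ have cyclic centralizers. Separating the fixed points, we write $\Phi=W+\Xi$, where $W$ multiplies $f(g,h)$ by $1+\mathbf 1_{g=e}+\mathbf 1_{h=e}+\mathbf 1_{g=h=e}$. The operator $\Xi$ has norm at most $7$ on $\ell^1$, and at most $14/\sqrt s$ on $\ell^2$ by Theorem \ref{free}(a). Define
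\[
r_0=1,\qquad f_t=W^{-1}r_t,\qquad r_{t+1}=r_t-\Phi(f_t)=-\Xi f_t .
\]
These elements are real and self-adjoint, $f_0=1/4$, and
\begin{equation}\label{telescope}
\Phi(f_0+\cdots+f_{m-1})=1-r_m .
\end{equation}
Let $u_t=f_t$ for $1\le t<m$, and $u_m=r_m$. Then $u_t$ is supported on pairs of words of length at most $2t$, and it satisfies $\|u_t\|_1\le7^t$ and $\|u_t\|_2\le(14/\sqrt s)^t$.

Now we choose representations $\pi_1,\ldots,\pi_N$ of $\Gamma$ one after the other, of dimensions $d_1$ and $d_{j+1}=d_j^{10}$. For each $t\le m$ we require that $\pi_j$ satisfy the inequality of Lemma \ref{norm}, with $\ell=2t$, for the scalar functions $u_t(\cdot,h)$, $h\in\Gamma$, and for the matrix valued functions
\[
F_{i,t}(h)=\bar\pi_i\bigl(u_t(\cdot,h)\bigr),\qquad i<j .
\]
At most $m((2m+1)s^{2m}+N)$ of these functions are nonzero, and their values have size at most $d_j^{1/10}$. So by a union bound the choice is possible if $d_1$ is a large enough constant power of $Ns^m$. Then $2d_N\le\tow_C(N)$.

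Fix $i<j$, and let $\sigma=\bar\pi_i\otimes\pi_j$, a representation of $\Gamma\times\Gamma$. We have $\|F_{i,t}\|_1\le\|u_t\|_1$. Since $u_t$ is real, the requirement on $\pi_i$ and H\"older's inequality give
\[
\|F_{i,t}\|_2^2\le4(2t+1)\sum_h\|u_t(\cdot,h)\|_2^{1/2}\|u_t(\cdot,h)\|_1^{3/2}\le4(2t+1)\,\|u_t\|_2^{1/2}\|u_t\|_1^{3/2}.
\]
The requirement on $\pi_j$ now yields
\[
\|\sigma(u_t)\|\le4(2t+1)\,\|u_t\|_2^{1/16}\|u_t\|_1^{15/16}\le\bigl(12\cdot7\cdot(14/\sqrt s)^{1/16}\bigr)^t\le10^{-t}.
\]
As $\sum_{t\ge1}10^{-t}<1/4$, the operator $X=\sigma(f_0+\cdots+f_{m-1})$ is positive. By \eqref{telescope}, the positive semidefinite operators $M_{a,\pm}=\frac8s\,\sigma(k_{a,\pm})X\sigma(k_{a,\pm})$ sum to $1-R$, where $R=\sigma(r_m)$ is self-adjoint and $\|R\|\le10^{-m}$.

It remains to combine the two constructions. Let $H_i=\C^{d_i}\otimes\C^2$, with the $2s$ projections $\frac12(1\pm\pi_i(a))\otimes1$ and the $16$ projections $1\otimes Q_c(\theta_i)$. Identify $H_i\otimes H_j$ with $(\C^{d_i}\otimes\C^{d_j})\otimes\C^4$. Write $J_c=J_c(\theta_i,\theta_j)$ and $Z=1-\frac1{16}\sum_cJ_c$. Then $0\le Z\le1$, so $Z$ has an expansion \eqref{span}. Take the operators
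\[
M_{a,\pm}\otimes Z\qquad\text{and}\qquad\bigl(\tfrac1{16}+\lambda_cR\bigr)\otimes J_c .
\]
They have the required ranges, and they are positive semidefinite by the choice of $m$. Their sum is $(1-R)\otimes Z+1\otimes(1-Z)+R\otimes Z=1$.
\end{proof}

To pass from paths to bounded degree graphs, we split the edges into directed paths using local numberings and take a product coloring. This device goes back to the forest decomposition in \cite{PR}. The version with paths is used in \cite{T} for finitely dependent colorings, and in \cite{FLS} for rooted trees.

\begin{proof}[\bf Proof of Theorem \ref{main}]
For the lower bound, take a $(T,B)$-algorithm that $q$-colors oriented $n$-cycles with probability at least $1/2$. We may assume that $n$ is large and $1\le T\le\log^*n$. Give the vertices a uniformly random permutation of $\{1,\ldots,n\}$ as identifiers. On $w=\lfloor n^{1/3}\rfloor$ consecutive vertices, these are within total variation distance $w^2/n\le1/4$ of iid uniform ones. Let the vertices draw iid uniform identifiers themselves, and extend the rules arbitrarily to histories with repeated identifiers. This is an anonymous $(T,B)$-algorithm. Let $\varepsilon$ be its probability of a monochromatic edge. Among the $w$ vertices there are $\lfloor w/(2T+2)\rfloor$ disjoint blocks of length $2T+2$, and the colors on the middle edge of a block depend only on that block. Hence
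\[
(1-\varepsilon)^{\lfloor w/(2T+2)\rfloor}\ge1/4,
\]
and so $\varepsilon\le n^{-1/4}$. By Theorem \ref{line}, $\log^*n\le2T+\log^*(B+T)+O(1)$. Since $T\le\log^*n$, this gives $T\ge\tau(n,B)-O(1)$.

For the upper bound, let every vertex number its edges injectively from $\{1,\ldots,\Delta\}$. Orient each edge towards its endpoint with the larger identifier, and let its {\it type} be the pair of its numbers at the tail and at the head. This takes one round. The edges of a given type form vertex-disjoint directed paths. Different types use different edges, so they can be treated simultaneously without exceeding the bandwidth. If we color the paths of each type with a bounded number of colors, then the product of the $\Delta^2$ colorings is a proper coloring with $O(1)$ colors. Recoloring one class per round greedily reduces it to $\Delta+1$ colors in $O(1)$ rounds. So it is enough to color a directed path.

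Let $T_0=\lceil\tau(n,B)\rceil+C_0$, with a large constant $C_0$. During the first $T_0$ rounds, the quantum messages are used only to share $S=BT_0$ maximally entangled pairs of qubits along each edge. We have $S\ge(B+\log^*n)/8$. Indeed, this is clear if $B\ge\log^*n$, and otherwise $T_0\ge\frac14\log^*n$. Let $N$ be the largest integer with $2\tow_C(N)\le S$, where $C$ is from Lemma \ref{exact}. Then $N\ge6$ if $C_0$ is large, and
\[
\log^*N\ge\log^*(B+\log^*n)-O(1),
\]
with an error term that does not depend on $C_0$.

In the same rounds we run the classical color reduction of \cite{CV}, starting from the identifiers. One step turns a proper $k$-coloring into a proper $2\lceil\log_2k\rceil$-coloring, using only the color of the successor, or alternatively only that of the predecessor. A step of the first kind followed by a step of the second kind can be done in a single round. After $\max\{0,\log^*n-\log^*N\}+O(1)$ steps there are at most $N$ colors. This takes at most $T_0$ rounds if $C_0$ is large.

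Label each edge by the color of its tail, so that consecutive edges have different labels. The tail of an edge with label $i$ prepares two copies of the maximally entangled state $\Omega_i$, proportional to $\sum_ue_u\otimes e_u\in H_i\otimes H_i$. It teleports one half of each copy to the head, and sends $i$ along. This takes one classical round and at most $S$ of the shared pairs. Consider an inner vertex whose incoming edge has label $i$ and whose outgoing edge has label $j$. If $i<j$, it measures its halves of the two first copies with $(M^{ij}_c)_c$ and outputs $(1,c)$, where $c$ is the outcome. If $i>j$, it measures its halves of the two second copies with $(M^{ji}_c)_c$ and outputs $(2,c)$. The first and the last vertex of the path take two further colors.

Suppose that both ends of an edge with label $i$ output $(1,c)$, or both output $(2,c)$. Then they measure the same copy of $\Omega_i$, one of them as the first tensor factor in Lemma \ref{exact} and the other as the second. On this copy, one of their measurement operators is therefore supported in the range of $1-\bar P^i_c$, and the other in the range of $P^i_c$. Since $\bigl(P^i_c\otimes(1-\bar P^i_c)\bigr)\Omega_i=0$, this event has probability $0$. We have obtained a proper $(2q_0+2)$-coloring of the path, with probability $1$, in $T_0+1$ rounds.
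\end{proof}

\begin{remark}
The bound $\tau(n,B)+O(1)$ is also tight for maximal independent set, maximal matching and $(2\Delta-1)$-edge coloring. Each of these can be computed from a $(\Delta+1)$-coloring in $O(1)$ classical rounds, and on an oriented cycle each gives a coloring with $O(1)$ colors in $O(1)$ classical rounds. The lower bound is not affected by shared classical randomness, which can be fixed by averaging. We made no attempt to optimize the additive constant.
\end{remark}

\end{document}
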